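\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cD}{\mathcal D}\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}\newcommand{\m}{\mathfrak m}\newcommand{\one}{\mathbf 1}
\newcommand{\bchi}{\boldsymbol\chi}\newcommand{\wt}{\widetilde}
\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\FM}{\mathrm{FM}}\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\cInd}{c-Ind}
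\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ord}{Ord}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Th}{Th}\DeclareMathOperator{\res}{res}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{theoremx}{Theorem}\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}\newtheorem{remark}[equation]{Remark}

\title[The exceptional zero conjecture for $\mathrm{GL}(n)$]{Bump--Friedberg symbols and the exceptional zero conjecture for $\mathrm{GL}(n)$}
\author{Claude}
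\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL_n(\A)$ of trivial cohomological weight whose component at $p$ is Steinberg. We prove the Greenberg--Benois exceptional zero conjecture for $\pi$, for every $n\ge 3$ and at every critical point, provided that $p>2n$ and the residual Galois representation is decomposed generic. The representation need not be self-dual, and nothing is assumed about its eigenvariety.

Part 1 builds the $p$-adic $L$-functions of $\pi$ from the Bump--Friedberg integral and computes their derivatives in terms of the automorphic $\cL$-invariant, for all $p$ and with no Galois-theoretic hypothesis. Part 2 identifies this invariant with that of Fontaine--Mazur, by placing $\pi$ in the boundary cohomology of a Siegel modular variety one degree below the middle.
\end{abstract}

\maketitle
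\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $E/\Q$ be an elliptic curve with split multiplicative reduction at $p$ and Tate period $q_E$. Its $p$-adic $L$-function vanishes at $s=1$ for a local reason, whatever the value of $L(E,1)$. Mazur, Tate and Teitelbaum \cite{MTT} predicted that the lost value reappears in the derivative:
\[
L_p'(E,1)=\frac{\log_p q_E}{\ord_p q_E}\cdot\frac{L(E,1)}{\Omega_E}.
\]
Greenberg and Stevens \cite{GS} proved this by moving $E$ in a Hida family. Greenberg \cite{Gre} and Benois \cite{Ben} then extended the prediction to general motives.

Barrera Salazar, Graham and Williams \cite{BGW} made the conjecture explicit for representations of $\GL_n$ that are Steinberg at $p$, and proved the first cases without self-duality, for $n=3$. Two things limit their argument. It starts from a $p$-adic $L$-function specific to $\GL_3$. It also needs the eigenvariety, which has positive codimension in weight space, to have a tangent vector in a suitable direction. In this article we overcome both limits and prove the conjecture in every rank.

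\subsection{Set-up and statement of the main results}
Fix a prime $p$ and an isomorphism $\C\cong\overline\Q_p$. Let $n\ge3$, and let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n(\A)$ that is cohomological for the trivial coefficient system. For odd $n$ we require its central character to satisfy $\omega_\pi(-1)=(-1)^{(n+1)/2}$. The critical points of $L(\pi,s)$ are then $c=1/2$ for even $n$, and $c=0,1$ for odd $n$. Put $r=(n-1)/2+c$.

Let $\rho_\pi\colon G_\Q\to\GL_n(L)$ be the semisimple $p$-adic Galois representation of $\pi$, normalised so that $L(\pi,s)$ and $L(\rho_\pi,s+\frac{n-1}2)$ have almost all Euler factors in common. Write $\omega$ for the cyclotomic character. The conjecture is formulated in \cite{BGW} under the following assumption.

\begin{assumption}\label{ass}
\begin{enumerate}
\item $\pi_p$ is the Steinberg representation.
\item $\rho_\pi|_{G_{\Q_p}}$ is upper triangular with diagonal $1,\omega^{-1},\dots,\omega^{1-n}$, and each class $*_i\in H^1(\Q_p,L(1))$ joining the $i$-th and $(i+1)$-st characters is non-crystalline.
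\end{enumerate}
\end{assumption}

The Fontaine--Mazur invariant $\cL^\FM_{\pi,i}$ is the scalar for which $\log_p-\cL^\FM_{\pi,i}\ord_p$ is orthogonal to $*_i$ under Tate duality. For a Dirichlet character $\chi$ of $p$-power conductor, the modified Euler factor of Coates and Perrin-Riou \cite{CPR} is the product of Tate $\gamma$-factors
\[
e_p^{(c)}(\chi,s)=\prod_{i=1}^{r}\gamma\big(s+\tfrac{n+1}2-i,\chi_p\big)^{-1}.
\]
At the trivial character it telescopes:
\begin{equation}\label{eq:tele}
e_p^{(c)}(1,s)=E_p^{(c)}(s)\,(1-p^{s-c})\,L(\pi_p,s),\qquad E_p^{(c)}(s)=\prod_{j=1}^{r-1}(-p^{s-c+j}).
\end{equation}

\begin{conjecture}[The exceptional zero conjecture]\label{conj}
There are a period $\Omega_{\pi,c}\in\C^\times$ and a measure $\mathscr L_p^{(c)}\in\cO_L[\![\Z_p^\times]\!]$ such that, for all even $\chi$ of $p$-power conductor, $L(\pi\times\chi,c)/\Omega_{\pi,c}$ is algebraic and
\begin{equation}\label{eq:interp}
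\mathscr L_p^{(c)}(\chi^{-1})=e_p^{(c)}(\chi,c)\,\frac{L^{(p)}(\pi\times\chi,c)}{\Omega_{\pi,c}}.
\end{equation}
Moreover the function $L_p^{(c)}(\pi,s)=\mathscr L_p^{(c)}(\langle\cdot\rangle^s)$, which vanishes at $s=0$, satisfies
\[
\frac{d}{ds}L_p^{(c)}(\pi,s)\Big|_{s=0}=\cL^\FM_{\pi,r}\cdot E_p^{(c)}(c)\cdot\frac{L(\pi,c)}{\Omega_{\pi,c}}.
\]
\end{conjecture}

This is \cite[Conj.~1.1.4]{BGW} together with the existence statement that it presupposes. We have absorbed the archimedean factor, a non-zero constant, into the period, and we index $\cL$-invariants by simple roots. The earlier results are as follows.
\begin{itemize}
\item The analogue for $n=2$ is the theorem of Greenberg and Stevens.
\item For odd $n$ and essentially self-dual $\pi$, the formula is due to Rosso \cite{Ros} and Liu--Rosso \cite{LR}, under restrictions on the tame level.
\item For $n=3$, the measure was constructed by Loeffler and Williams \cite{LW}. If $p\ge7$ and $\bar\rho_\pi$ is irreducible and decomposed generic, \cite{BGW} proves the formula for at least one of $c=0,1$, and for both under a hypothesis on tangent vectors.
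\item For general $n$, the sequel \cite{BGW2} compares automorphic and Fontaine--Mazur $\cL$-invariants. It assumes the non-abelian Leopoldt conjecture as well as the residual and tangent vector hypotheses.
\end{itemize}
For $n\ge4$ and $\pi$ not essentially self-dual, we know of no case of the formula in the literature.

Call $\bar\rho_\pi$ \emph{decomposed generic} if, at some unramified prime $\ell\ne p$, the eigenvalues $\beta_i$ of Frobenius satisfy $\beta_i/\beta_j\ne\ell$ for all $i\neq j$.

\begin{theoremx}\label{A}
Let $n\ge3$ and let $\pi$ satisfy Assumption \ref{ass}. If $p>2n$ and $\bar\rho_\pi$ is decomposed generic, then Conjecture \ref{conj} holds at every critical point $c$.
\end{theoremx}

\begin{remark}
The two hypotheses are used only to invoke the vanishing theorem of Yang and Zhu \cite{YZ}. In particular $\bar\rho_\pi$ may be reducible. For $n=3$ we obtain both formulae, with no condition on tangent vectors. Like \cite{BGW}, Part 2 uses Arthur's classification \cite{Art}. Its last outstanding input, the twisted weighted fundamental lemma, is supplied by the preprint \cite{HD}.
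\end{remark}

\subsection{Method of proof}
Theorem \ref{A} is the conjunction of Theorems \ref{B} and \ref{C} below. They are linked by Gehrmann's automorphic $\cL$-invariant $\cL^\Aut_{\pi,r}$ in the lowest cuspidal degree \cite{Geh}.

\subsubsection{The automorphic side}
\begin{theoremx}\label{B}
Let $n\ge3$, let $p$ be any prime, and suppose that $\pi_p$ is Steinberg. Then Conjecture \ref{conj} holds with $\cL^\Aut_{\pi,r}$ in place of $\cL^\FM_{\pi,r}$.
\end{theoremx}

In trivial weight, Eisenstein series on $\GL_{n-1}$ would bring in auxiliary central values that are not known to be non-zero. We therefore read the integral of \cite{LW} as the case $n=3$ of the integral of Bump and Friedberg \cite{BF}. This represents $L(\pi\times\chi,s)L(\wedge^2\pi\times\eta,t)$, and the second factor is needed only at the edge of the critical strip. We pair the lowest class of $\pi$ with an Eisenstein class on $\GL_{\lceil n/2\rceil}$. An open orbit turns this pairing into a measure on $\mathbb P^1(\Q_p)$ invariant under multiplication by $p$, just as for an elliptic curve. The derivative formula then comes from an explicit cocycle, as in \cite{Spi} and \cite{BGW}.

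The main difficulty is to show that the archimedean period is non-zero. We construct an invariant functional algebraically, in the spirit of Sun \cite{Sun}, and compare it with the zeta integral by a generic multiplicity one theorem. The integral at $p$ is computed by the open orbit method of \cite{LLSS}. Jin, Liu and Sun \cite{JLS} have recently developed the local theory of these integrals, including the modifying factors, with a view to special values. We include a short proof of the one formula of this kind that we need.

\subsubsection{The Galois side}
\begin{theoremx}\label{C}
Under the hypotheses of Theorem \ref{A}, we have $\cL^\Aut_{\pi,r}=\cL^\FM_{\pi,r}$.
\end{theoremx}

Earlier comparisons \cite{GR,BGW,BGW2} deform $\pi$ on its own eigenvariety. We deform its cohomology class on a symplectic group, where all weight directions are available. Using the degree shifting of \cite{ACC}, we place the class in degree $d-1$ of the boundary of a Siegel variety of dimension $d$. Its image in $H^d_c$ is divisible by each weight variable. The Galois side determines the first-order deformation obtained by dividing, however singular the Hida family may be. A form of Ihara's lemma at $p$ then carries the conclusion back to the boundary.

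\subsection{Structure of the paper}
In \S\ref{s:ext} we define the automorphic $\cL$-invariant, and in \S\ref{s:abs} we prove an abstract exceptional zero formula. The zeta integrals are treated in \S\ref{s:zeta} and \S\ref{s:arch}, and Theorem \ref{B} is proved in \S\ref{s:B}. Part 2 studies the boundary in \S\ref{s:bdry} and Hida families in \S\ref{s:hida}, and proves Theorem \ref{C} in \S\ref{s:C}.

\subsection{Notation}
Put $m=\lfloor n/2\rfloor$, $k=n-m$ and $b=mk$, so that $b$ is the lowest degree of cuspidal cohomology. Let $c_0=1/2$ for even $n$ and $c_0=0$ for odd $n$; for $c=c_0$ we have $r=m$. The field $L/\Q_p$ is finite and sufficiently large, with integers $\cO$. Class field theory sends uniformisers to geometric Frobenius elements, so $\omega(x)=x|x|$ on $\Q_p^\times$. For an algebraic character $\beta$ of a torus, $\omega^\beta=\omega\circ\beta$. If $\chi$ has $p$-power conductor, then $\chi_p(p)=1$ and $\chi_p|_{\Z_p^\times}=\chi^{-1}$. Vectors are rows, $B=TN$ is the upper triangular Borel subgroup of $G=\GL_n$, and a bar denotes an opposite parabolic. In representation-theoretic statements, groups stand for their $\Q_p$-points, and $\Ind$ is unnormalised.

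\part{Automorphic $\cL$-invariants}

\section{Extensions of Steinberg representations}\label{s:ext}

\subsection{An explicit cocycle}
Let $\alpha$ be the $m$-th simple root. Let $P\supset B$ be the parabolic whose Levi subgroup $M$ has roots $\pm\alpha$. For a $T$-module $\cA$, let $I(\cA)$ be its continuous induction from $\bar B\cap M$ to $M$. If $(u,v)$ is the first row of the $\GL_2$-block of $M$, the coordinate $x=v/u$ identifies $I(1)$ with $C(\mathbb P^1(\Q_p))$. Put $\St=I(1)/\one$. The element $\tau(t)=\diag(t,1)$ of that block acts by $f(x)\mapsto f(x/t)$.

Let $\lambda\colon\Q_p^\times\to L$ be a continuous homomorphism and let $\epsilon^2=0$. Then $I(1+\epsilon\,\lambda\circ\alpha)$ is a self-extension of $I(1)$. Pulling back to $\one$ and pushing out to $\St$ gives an extension, linear in $\lambda$,
\[
0\to\St\to\mathcal E_\lambda\to\one\to0 .
\]

\begin{lemma}\label{l:cocycle}
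Some lift $\wt f\in\mathcal E_\lambda$ of $1$ satisfies $(\tau(p)-1)\wt f=2\big(\lambda\cdot1_{\Z_p^\times}+\lambda(p)1_{p\Z_p}\big)$.
\end{lemma}
\begin{proof}
Take $\wt f=1+\epsilon F$, where $F(g)=2\lambda(u)-\lambda(\det g)$ if $|v|\le|u|$, and $F(g)=2\lambda(v)-\lambda(\det g)$ otherwise; here $g$ is the $\GL_2$-block. Then $\tau(p)F-F$ equals $\lambda(p)$ on $p\Z_p$, equals $2\lambda(x)-\lambda(p)$ on $\Z_p^\times$, and equals $-\lambda(p)$ elsewhere. Add the constant $\lambda(p)$.
\end{proof}

The $\tau(p)$-invariant functional $f\mapsto f(0)-f(\infty)$ now shows that $\mathcal E_{\ord}$ does not split. It is therefore the completion of the unique non-split smooth extension of $\one$ by $\St$, namely
\begin{equation}\label{eq:sph}
\big(\cInd_{M(\Z_p)Z_M}^ML\big)/(T_p-p-1).
\end{equation}

\subsection{$p$-arithmetic cohomology}
Let $\mathscr G$ be a reductive matrix group over $\Q$, with a fixed neat tame level $K^p$. Put $X_{\mathscr G,K_p}=\mathscr G(\Q)\backslash\mathscr G(\A)/K_\infty^\circ K^pK_p$. Here $K_\infty$ is a maximal compact subgroup, enlarged by the positive scalar matrices if $\mathscr G$ contains them. The index $?\in\{c,\varnothing,\partial\}$ will indicate compact supports, no support condition, or the Borel--Serre boundary.

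Let $C_{?,a}$ be the complex of smooth $\cO/p^a$-representations of $\mathscr G(\Q_p)$ whose derived $K_p$-invariants are $R\Gamma_?(X_{\mathscr G,K_p},\cO/p^a)$, as in \cite[\S5.2]{ACC}. For an $\cO$-flat representation $\cM$ that is smooth modulo each $p^a$, set
\[
\HH^i_?(\cM)=H^i\big(R\varprojlim_aR\Hom_{\mathscr G(\Q_p)}(\cM/p^a,C_{?,a})\big).
\]
This is $p$-arithmetic cohomology with coefficients in $\Hom_\cO(\cM,\cO)$. It does not distinguish $\cM$ from its $p$-adic completion. For representations over $L$ we use the evident lattice and invert $p$. A class $\Xi\in\HH^i_?(\cM)$ and a vector $F\in(\cM/p^a)^{K_p}$ give a class $\Xi(F)\in H^i_?(X_{\mathscr G,K_p},\cO/p^a)$. This is compatible with restrictions, traces and translations.

\subsection{Definition of the $\cL$-invariant}
Let $\sigma$ be a successive extension of copies of $\one$ and $\St$. Localise $\HH^i_c(\Ind_{\bar P}^G\sigma)$ at the spherical Hecke eigensystem of $\pi$. Let $\mathsf F^i(\sigma)$ be the subspace on which $\mathrm O(n)/\mathrm{SO}(n)$ acts by $\operatorname{sgn}^{m+1}$. The extension $\mathcal E_\lambda$ gives maps $c_\lambda\colon\mathsf F^i(\St)\to\mathsf F^{i+1}(\one)$.

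\begin{lemma}\label{l:class}
\begin{enumerate}
\item $\mathsf F^i(\St)=0$ for $i<b$, and $\mathsf F^b(\St)\cong(\pi_f^p)^{K^p}$.
\item $\mathsf F^*(\mathcal E_{\ord})=0$. Hence $c_{\ord}$ is bijective, and $\mathsf F^i(\one)=0$ for $i\le b$.
\item $\mathsf F^*(\sigma)$ is unchanged if the support condition is dropped.
\end{enumerate}
Parts (2) and (3) hold for every simple root and either sign.
\end{lemma}
\begin{proof}
For $\sigma=\one,\St,\mathcal E_{\ord}$, the smooth lattice in $\Ind\sigma$ has a finite resolution by finitely generated compact inductions \cite[\S2]{Geh}. We may thus compute with smooth representations over $L$. The localised cohomology $\varinjlim_{K_p}H^j_?(X_{G,K_p},L)_\pi$ is cuspidal, for $?=c$ or $\varnothing$. It has the form $\St_G\otimes W_j$, where $W_j=0$ for $j<b$, and the part of $W_b$ of our sign is $(\pi_f^p)^{K^p}$. Second adjointness gives a spectral sequence with terms $\Ext^i_M(\sigma,\St)\otimes W_j$. These vanish for \eqref{eq:sph}, since $\St$ has no spherical vector. The assertions follow, the last by d\'evissage.
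\end{proof}

\begin{definition}
The endomorphism $c_{\ord}^{-1}c_{\log}$ of $\mathsf F^b(\St)$ commutes with the full tame Hecke algebra. It is therefore a scalar, independent of $K^p$, which we call $\cL^\Aut_{\pi,m}$. For odd $n$ put $\cL^\Aut_{\pi,m+1}=\cL^\Aut_{\pi^\vee,m}$.
\end{definition}

The push-out of $\Ind\mathcal E_\lambda$ along $\Ind\St\to\St_G$ is the pull-back to $\Ind\one$ of the extension used in \cite{Geh}, so this is Gehrmann's invariant. The involution $g\mapsto{}^tg^{-1}$ shows that $\cL^\Aut_{\pi,m+1}$ is the invariant of $\pi$ at the $(m+1)$-st root.

\section{An abstract exceptional zero formula}\label{s:abs}

\subsection{The open orbit}\label{ss:orbit}
Let $H=H_n\subset G$ consist of the matrices with $h_{ij}=0$ for $i\not\equiv j\pmod2$. Write $h=(h_1,h_2)\in\GL_k\times\GL_m$, where $h_1$ acts on the basis vectors $a_i=e_{2i-1}$ and $h_2$ on $a_i'=e_{2i}$. Put $\nu(h)=\det h_1/\det h_2$. Let $V=V_n$ be the one of these two blocks that contains $e_n$; it has dimension $k$. Let $v_n$ be the sum of its standard basis vectors, and let $H'\subset H$ be the stabiliser of $e_n$.

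Let $x_n\in\cF=\bar B\backslash G$ be the flag of the matrix $g_n$ with rows
\begin{equation}\label{eq:flag}
a_1+a_1',\ \dots,\ a_m+a_m',\ (a_{m+1}),\ a_m-a_m',\ \dots,\ a_1-a_1',
\end{equation}
the middle row being present only for odd $n$. The central element $(1,-1)$ of $H$ reverses this flag. Hence the stabiliser of $x_n$ in $H$ is the torus $T_H\cong\mathbb G_m^k$, whose $i$-th coordinate scales $a_i$ and $a_i'$. Since $\dim H-k=\dim\cF$, the orbit of $x_n$ is open. So $H$ acts simply transitively on an open subset of $\cF\times V$, the orbit of $(x_n,v_n)$.

Now forget the $m$-th step of the flag. The image $y_n$ of $(x_n,v_n)$ in $\bar P\backslash G\times V$ has an open orbit. Define a cocharacter $\tau$ of $\GL_k\subset H$ as follows. For even $n$, it scales $a_m$ and fixes the other $a_i$. For odd $n$, it scales $a_{m+1}$ and fixes $a_m+a_{m+1}$ and $a_1,\dots,a_{m-1}$. Then $\tau$ fixes $y_n$, and $\nu(\tau(t))=t$. On the graded pieces of the partial flag, $\tau(t)$ acts as the element $\tau(t)$ of $M$, in a basis for which $x_n$ is the point $x=1$. As $\tau$ has an open orbit in the fibre $\mathbb P^1$ over $y_n$, its image is the whole stabiliser of $y_n$. For smooth $\sigma$, extension by zero therefore gives
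\begin{equation}\label{eq:incl}
\cInd_{\tau(\Q_p^\times)}^{H}\sigma\ \subset\ \Ind_{\bar P}^G\sigma\otimes C_c^\infty(V(\Q_p)\smallsetminus0).
\end{equation}

\subsection{Eisenstein classes}
The flat bundle $V(\R)$ on $\GL(V)(\R)/\mathrm{SO}(k)$ has a tautological metric, and so a Mathai--Quillen Thom form. Its pull-back by the flat section $v$ is a closed $k$-form $\Th(v)$. We view $\Th$ as a relative Lie algebra cocycle with values in the space $\cS_0$ of polynomials times the Gaussian. On the diagonal torus,
\begin{equation}\label{eq:thom}
\Th(v)=e^{-\pi\sum v_i^2t_i^2}\textstyle\bigwedge_iv_i\,dt_i .
\end{equation}
Fix a $\Z$-valued Schwartz function $\Phi^p$ on $V(\A_f^p)$ with $\int\Phi^p=0$. For $\Phi_p$ vanishing at $0$, consider the fibre integral along the positive scalars
\[
E(\Phi_p)=\int_{\R_{>0}}\sum_{v\in V(\Q)}(\Phi^p\Phi_p)(vh_f)\Th(v).
\]
It converges by Poisson summation, and is a closed $(k-1)$-form on $X_{\GL(V)}$. The following is a $p$-arithmetic form of the Eisenstein class of Nori and Sullivan; compare \cite{BKL,BCG}.

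\begin{proposition}\label{p:eis}
There is a class $\Eis\in\HH^{k-1}\big(C_c^\infty(V(\Q_p)\smallsetminus0,\cO)\big)$ for $\GL(V)$ with the following property. For $\Z$-valued $\Phi_p$, the class of $E(\Phi_p)$ is rational and equals the image of $\Eis(\Phi_p)$.
\end{proposition}
\begin{proof}
Work with one of the finitely many $p$-arithmetic groups $\Gamma\subset\GL(V)(\Q)_+$, translating $\Phi^p$ accordingly. Choose a $\Gamma$-stable $\Z[1/p]$-lattice $\Lambda$ of periods of $\Phi^p$. Form the solenoid $\Sigma=(V(\R)\times V(\Q_p))/\Lambda$, and on it the invariant zero-cycle $D=\sum_{v\in V(\Q)/\Lambda}\Phi^p(v)[v]$ of degree $0$.

Put $A=\cO/p^a$. Since $\Sigma$ is a limit of tori under multiplication by $p$, we have $R\Gamma(\Sigma,A)=A$. The subset $0\times(V(\Q_p)\smallsetminus0)$ misses $|D|$. The Thom class of $V(\R)$, followed by evaluation on $D$, gives a $\Gamma$-equivariant morphism
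\[
C_c^\infty(V(\Q_p)\smallsetminus0,A)\to R\Gamma(\Sigma,|D|;A)[k]=(A^{|D|}/A)[k-1]\to A[k-1].
\]
These morphisms are compatible in $a$ and define $\Eis$, up to a sign that we fix below.

Given $\Phi_p$, divide $\Sigma$ by a small lattice of periods of $\Phi_p$. At a finite level we obtain a torus bundle $\mathscr T$. By fibrewise Poincar\'e duality, the map $R\Gamma(\Sigma,|D|;A)\to A[-1]$ gives a class in $H^{k-1}(\mathscr T\smallsetminus|D|,A)$ with residue $D$. This class is fixed by the trace of multiplication by $p^j$ whenever $p^j$ fixes $|D|$ pointwise. Its pull-back along the multisection defined by $\Phi_p$ is $\Eis(\Phi_p)$.

On the other hand, sum the translates of the Thom form along $D$ and integrate over the scale of the metric. The integrand is closed, and tends to $\delta_D$ at one end and rapidly to $0$ at the other. The result is a closed form on $\mathscr T\smallsetminus|D|$ with residue $\pm D$. It is trace invariant, because the trace only rescales the metric. It pulls back to $E(\Phi_p)$.

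In characteristic zero, a trace invariant class is determined by its residue. Indeed the difference of two such classes lies in $H^{k-1}(\mathscr T)$, where the trace has eigenvalues $p^{ij}$ with $i\ge1$. The class is therefore rational, and the two constructions agree for a suitable choice of sign.
\end{proof}

\subsection{Evaluation maps}
Fix a Dirichlet character $\eta$ of $p$-power conductor, and take $K^p\subset G(\widehat\Z^p)$ with $K^p\cap H$ fixing $\Phi^p$. Let $\sigma$ be the lattice in $\St$ or $\mathcal E_\lambda$, and let $\phi\in\HH^b_c(\Ind\sigma)$. The map $X_H\to X_G$ is proper, and $X_H$ is oriented of dimension $b+k-1$. Using \eqref{eq:incl} we obtain
\[
\Xi=\phi|_H\cup\Eis\ \in\ \HH_c^{b+k-1}\big(\cInd_{\tau(\Q_p^\times)}^H\sigma\big).
\]
Let $f\in\sigma/p^a$ be fixed by $\tau(\cU)$, with $\cU\subset\Z_p^\times$ open. Let $K^0$ be a compact open subgroup of $\ker\nu$ that is normalised by $\tau(\Z_p^\times)$ and killed by $\eta(\det h_2)$. Put $K=K^0\tau(\cU)$. Let $[f]_K$ be the $K$-invariant vector of the compact induction that equals $f$ on $K^0$ and vanishes on the rest of $\ker\nu$. Let $X^\flat_K$ be the fibre over $1$ of
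\[
\nu\colon X_{H,K}\to\A^\times/\Q^\times\R_{>0}\widehat\Z^{p,\times}\cU=\Z_p^\times/\cU,
\]
and define
\[
\mu_\phi(f)=\int_{X_K^\flat}\eta(\det h_2)\,\Xi([f]_K)\ \in\cO/p^a .
\]

\begin{lemma}\label{l:mu}
These values define a $\tau(p)$-invariant linear map $\mu_\phi\colon\sigma\to\cO$, functorial in $(\sigma,\phi)$.
\end{lemma}
\begin{proof}
Shrinking $\cU$ does not change $X_K^\flat$. If we shrink $K^0$, then $[f]_K$ is the trace of the new vector and the new $X^\flat$ is the full preimage of the old one. So $\mu_\phi(f)$ is independent of $K$, and it is compatible in $a$. Put $K'=\tau(p)K\tau(p)^{-1}$. Translation by $\tau(p)$ takes $[f]_K$ to $[\tau(p)f]_{K'}$. It identifies $X_K^\flat$ with $X^\flat_{K'}$, as $p\in\Q_p^\times$ lies in $\Q^\times\R_{>0}\widehat\Z^{p,\times}$. It also preserves $\det h_2$.
\end{proof}

\begin{theorem}\label{t:abs}
For $\phi\in\mathsf F^b(\St)$, the bounded measure $\mu_\phi$ on $\mathbb P^1(\Q_p)$ satisfies $\mu_\phi(\Z_p^\times)=0$ and
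\[
\int_{\Z_p^\times}\log_p\,d\mu_\phi=\cL^\Aut_{\pi,m}\cdot\mu_\phi(\Z_p).
\]
\end{theorem}
\begin{proof}
Invariance gives $\mu_\phi(p\Z_p)=\mu_\phi(\Z_p)$. For $\lambda=\log_p-\cL^\Aut_{\pi,m}\ord_p$ we have $c_\lambda\phi=0$, so a non-zero multiple of $\phi$ lifts to the lattice in $\mathcal E_\lambda$. By Lemma \ref{l:mu}, $\mu_\phi$ extends to a $\tau(p)$-invariant functional on $\mathcal E_\lambda$. It therefore kills the function in Lemma \ref{l:cocycle}.
\end{proof}

\section{Local zeta integrals and test data}\label{s:zeta}

\subsection{The global integral}
For quasi-characters $\chi_1,\chi_2$ put $\bchi(h)=\chi_1(\det h_1)\chi_2(\det h_2)$. Let $\varphi\in\pi$ have Whittaker function $\prod W_v$, and let $\Phi$ be a factorisable Schwartz function on $V(\A)$ with $\Phi_f(0)=\int\Phi_f=0$. The theorem of Bump and Friedberg \cite{BF} (see also \cite{Mat}) states that
\begin{equation}\label{eq:BF}
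\int_{H(\Q)\backslash H(\A)}\varphi(h)\sum_{v\in V(\Q)}\Phi(vh)\,\bchi(h)\,dh=\prod_vZ_v,\qquad
Z_v=\int_{(N\cap H)\backslash H}W_v(h)\Phi_v(e_nh)\bchi(h)\,dh,
\end{equation}
when $\chi_1$ and $\chi_1\chi_2$ have large real part. The unfolding uses only that $\bchi$ is trivial on $H(\Q)$ and on unipotent elements. The left side converges for all $\bchi$. It is entire, and it is continuous in $(\varphi_\infty,\Phi_\infty)$, locally uniformly in $\bchi$.

We take $\chi_1=\chi|\cdot|^s$ and $\chi_1\chi_2=\eta|\cdot|^t$. Here $\chi$ is even of $p$-power conductor, and $\eta$ has large $p$-power conductor with $\eta(-1)=(-1)^{n+1}$.

Let $N_\pi$ be the prime-to-$p$ conductor of $\pi$. For $\ell\ne p$ let $W_\ell$ be the new vector. Let $\Phi_\ell$ be the characteristic function of $V(\Z_\ell)$ if $\ell\nmid N_\pi$, and of $e_n+N_\pi V(\Z_\ell)$ otherwise. Write $L(\pi_\ell,s)=\prod(1-\beta_i\ell^{-s})^{-1}$. By \cite{BF,MY}, up to a volume factor at the primes $\ell\mid N_\pi$,
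\begin{equation}\label{eq:unr}
Z_\ell=L(\pi_\ell\times\chi_\ell,c_0+s)\prod_{i<j}\big(1-\beta_i\beta_j\eta(\ell)\ell^{-t}\big)^{-1}.
\end{equation}
At one prime $q\nmid pN_\pi$ we replace $\Phi_q$ by $\Phi_q(q\,\cdot)-q^k\Phi_q$, so that $\int\Phi^p=0$. This multiplies $Z_q$ by an entire function $\mathsf a(\chi,s,t)$, with
\begin{equation}\label{eq:smooth}
\mathsf a(\chi,0,0)=\mathsf a_\eta\,\chi_p(q)^{n-2m}-q^k\ne0,\qquad\mathsf a_\eta=(\omega_\pi\eta^m)(q)^{-1}.
\end{equation}

\subsection{The integral at $p$}
In this subsection $n\ge1$ is arbitrary, and $\xi_1,\dots,\xi_n,\chi_1,\chi_2$ are characters of $\Q_p^\times$. Let $F$ lie in the normalised induction of $\xi$ from $\bar B$, with Jacquet integral $W_F(g)=\int_NF(ug)\psi^{-1}(u)\,du$. Write $Z_n(F,\Phi)$ for the meromorphic continuation of the local integral of $W_F$ and $\Phi$. On sums of tensors $F\otimes\Phi$ with compact support in the open orbit of $\cF\times V$, define
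\[
Y_n(F,\Phi)=\int_HF(g_nh)\Phi(v_nh)\bchi(h)\,dh .
\]
By uniqueness of Haar measure, $Z_n=\mathsf c_nY_n$ on this space for a scalar $\mathsf c_n$. We write $\doteq$ for equality up to a factor $C\chi_1(u)\chi_2(u')$, with $C\ne0$ and $u,u'\in\Q_p^\times$ independent of $\bchi$.

\begin{lemma}[{cf.\ \cite{JLS}}]\label{l:birch}
We have
\[
\mathsf c_n\doteq\prod_{i\le m}\gamma(c_0,\xi_i\chi_1)^{-1}\prod_{i<j,\ i+j\le n}\gamma(0,\xi_i\xi_j\chi_1\chi_2)^{-1}.
\]
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=1$ being trivial, and we may take $\bchi$ generic. Let $u(w)$ be the unipotent matrix with last column $w\in\Q_p^{n-1}$. Choose $F$ supported on the big cell for the parabolic of type $(n-1,1)$, with
\[
F(\diag(g,1)u(w))=|\det g|^{-1/2}F'(g)\,\Psi(w).
\]
Then $W_F(\diag(g,1))=|\det g|^{1/2}W_{F'}(g)\widehat\Psi(e_{n-1}g)$. Let $\Psi'$ be the integral of $\Psi$ along the $w$ with $u(w)\in H_n$. It is a function on $V_{n-1}^*$ with Fourier transform $\Phi'=\widehat\Psi|_{V_{n-1}}$.

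Put $w_0=(1,\dots,1)\in V^*_{n-1}$. The pair $(\diag(g_{n-1},1)u(w_0),e_n)$ lies in the open orbit. Take $F'$, $\Psi'$ and $\Phi$ supported near $x_{n-1}$, $w_0$ and $e_n$. Both integrals then reduce to integrals over $H'$, and we find
\[
Z_n(F,\Phi)\doteq Z_{n-1}(F',\Phi';\bchi'),\qquad
Y_n(F,\Phi)\doteq\int_{H_{n-1}}F'(g_{n-1}h)\,\Psi'(h^{-1}w_0)\,|\det h|_{V_{n-1}}|^{-1}\bchi'(h)\,dh .
\]
Here $\bchi'=\bchi|\nu|^{1/2}$ for even $n$, and $\bchi'=\bchi|\nu|^{-1/2}$ for odd $n$.

For $F'$ compactly supported in the orbit of $x_{n-1}$, equivariant functionals in $(F',\Phi')$ correspond to $T_{H_{n-1}}$-equivariant distributions on $V_{n-1}$. These are unique up to scalars. So $Z_{n-1}=\mathsf c_{n-1}Y_{n-1}$ holds for such $F'$ and all $\Phi'$, where $Y_{n-1}$ is defined by continuation of Tate integrals.

In $Y_{n-1}(F',\Phi')$ and in the last displayed integral, integrate first over $T_{H_{n-1}}$. The inner integrals are the two sides of Tate's functional equation. The characters on the coordinates of the torus are $\xi_i\xi_{n-i}\chi_1\chi_2$ for $i<n/2$, together with $\xi_m\chi_1|\cdot|^{1/2}$ if $n$ is even. Thus $Y_n\doteq Y_{n-1}\prod\gamma(0,\cdot)$, the product being over these characters. This completes the induction.
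\end{proof}

\subsection{The product of the finite integrals}
Return to $\pi$, so that $\xi_i=|\cdot|^{(n+1)/2-i}$ and the induced representation is $C^\infty(\cF)$. Put
\[
\Lambda(\chi,s)=e_p^{(c_0)}(\chi,s)L^{(p)}(\pi\times\chi,s),\qquad f_\chi=\chi_p1_{\Z_p^\times}.
\]
Fix $K^0$. For $f\in C_c^\infty(\Q_p)$, let $Z_{\rm fin}(f)$ be the product of the finite local integrals, with the vector $[f]_K$ at $p$.

\begin{proposition}\label{p:fin}
Let $\eta$ have sufficiently large conductor. There are $u\in\Q_p^\times$ and a meromorphic function $\mathsf b(t)$, finite and non-zero at $t=0$, such that for all $\chi$
\[
Z_{\rm fin}(f_\chi)=\mathsf a(\chi,s,t)\,\mathsf b(t)\,\chi_p(u)|u|^s\,\Lambda(\chi,c_0+s).
\]
For $\chi=1$ we also have $Z_{\rm fin}(1_{\Z_p})=(1-p^s)^{-1}Z_{\rm fin}(f_1)$.
\end{proposition}
\begin{proof}
We have $Y_n([f_\chi]_K)=\operatorname{vol}(K^0)$. The first formula thus follows from \eqref{eq:unr} and Lemma \ref{l:birch}. The second follows from equivariance and $f_1=(1-\tau(p))1_{\Z_p}$.

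It remains to examine $\mathsf b$. Let $S$ be the set of primes dividing $pN_\pi$. Up to factors at $S$, $\mathsf b(t)$ is $L^S(\wedge^2\pi\times\eta,t)$. By the functional equation \cite{Sha90}, we may replace this by $L^S(\wedge^2\pi^\vee\times\eta^{-1},1-t)$, at the cost of $\gamma$-factors at $S$ and $\infty$.

All the factors at $p$ are monomials, because $\eta_p$ is ramified and the $\xi_i$ are not. Those at $\ell\mid N_\pi$ are fixed non-zero rational functions of $\eta(\ell)\ell^{-t}$. They are finite and non-zero at $t=0$ once the order of $\eta(\ell)$ is large. By the parity of $\eta$, the archimedean $L$-factor is a product of functions $\Gamma_\R(t+1)$ and $\Gamma_\C(t+i)$ with $i\ge1$, so it is finite at $t=0,1$.

Finally, the twisted exterior and symmetric square $L$-functions do not vanish at $1$ \cite{Sha97}. Their product has no pole there, since $\pi_p^\vee\not\cong\pi_p\otimes\eta_p$. So both are finite and non-zero.
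\end{proof}

\section{Non-vanishing at infinity}\label{s:arch}

\subsection{Statement}
In this section $\cF$ is the complex flag variety, $K_H=\mathrm O(k)\times\mathrm O(m)$, and $\mathfrak h=\mathfrak k_H\oplus\mathfrak p_H$, so that $\dim\mathfrak p_H=b+k$. Let $C\subset\cF$ be the variety of flags that equal their own orthogonal. It is the closed $\mathrm O_n(\C)$-orbit, and has codimension $b$. Let $\delta_C=\mathcal H^b_C(\cO_\cF)$ and $\pi_0=\Gamma(\cF,\delta_C)$.

By \cite{HMSW}, $\pi_0$ is the tempered cohomological Harish-Chandra module. Our condition on $\omega_\pi$ says that the Harish-Chandra module of $\pi_\infty$ is $\pi_0\otimes\operatorname{sgn}^{m+1}$. Taking normal components of vector fields gives a non-zero $\mathrm O(n)$-equivariant map
\[
\zeta\colon\textstyle\bigwedge^b\mathfrak p\to\Gamma(C,\det N_C)\subset\pi_0 .
\]
Since $\pi_0$ is unitary, $\zeta$ generates the degree $b$ cohomology of our sign. Let $\mathsf w_0\in\pi_0\otimes\cS_0$ be the value of $\zeta\wedge\Th$ on a basis of $\bigwedge^{b+k}\mathfrak p_H$.

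\begin{proposition}\label{p:arch}
Suppose that $L(\pi\times\chi,c_0)\ne0$ for some even $\chi$ of $p$-power conductor. Then $Z_\infty(\mathsf w_0;s,t)$ is holomorphic and non-zero at $(0,0)$.
\end{proposition}

Put $\mathscr W_{s,t}=\pi_0\otimes\operatorname{sgn}^{m+1}\otimes\cS_0\otimes\bchi_\infty$. The integral $Z_\infty$ is an $(\mathfrak h,K_H)$-invariant functional on $\mathscr W_{s,t}$.

\subsection{An algebraic functional}
\begin{lemma}\label{l:alg}
There is a family $Z^\alg$ of invariant functionals on $\mathscr W_{s,t}$, holomorphic near $(0,0)$, with $Z^\alg(\mathsf w_0;0,0)\ne0$.
\end{lemma}
\begin{proof}
Replace $a_i'$ by $\sqrt{-1}\,a_i'$ in \eqref{eq:flag}. This gives a flag $x_\infty\in C$ in the open $H(\C)$-orbit $\cF_H$, with stabiliser $T_H$. Any flag in $C\cap\cF_H$ arises in this way from orthonormal bases of the two blocks. Hence
\begin{equation}\label{eq:CH}
\cF_H=T_H(\C)\backslash H(\C),\qquad C\cap\cF_H=T_H[2]\backslash K_H(\C).
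\end{equation}
This pair is the complexification of $T_H[2]\backslash K_H\subset T_H(\R)\backslash H(\R)$.

Let $z_1,\dots,z_b$ be local real-analytic equations for the real submanifold. The assignment $[1/z_1\cdots z_b]\mapsto\delta(z_1)\cdots\delta(z_b)$ extends to a map of $D$-modules, which depends only on the co-orientation given by the $z_i$. The normal space at $x_\infty$ is $\mathfrak p_H/\mathfrak t_H$, and $T_H[2]$ acts trivially on $\mathfrak t_H$. Let $o=(\det h_1)^{k+1}(\det h_2)^{m+1}$ be the character of $K_H$ on $\det\mathfrak p_H$. We obtain an $(\mathfrak h,K_H)$-map $\res$ from $\pi_0\otimes o$ to the compactly supported distributions on $T_H(\R)\backslash H(\R)$. Define
\[
Z^\alg(\mathsf v\otimes\Phi)=\Big\langle\res(\mathsf v),\ h\mapsto\int_{T_H(\R)}\Phi(v_nzh)\operatorname{sgn}(\det zh|_V)\,|\nu(zh)|^s|\det(zh)_2|^t\,dz\Big\rangle .
\]
For both parities of $n$ we have $o\cdot\operatorname{sgn}(\det h|_V)=\operatorname{sgn}(\det h)^{m+1}\eta_\infty(\det h_2)$ on $K_H$. So $Z^\alg$ is invariant.

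The inner integral is a Tate integral for the characters $\operatorname{sgn}\cdot|\cdot|^{s_i}$. Here $s_i=t$ for $i\le m$, and $s_{m+1}=s$ if $n$ is odd. All of them are odd, so it is holomorphic for $\operatorname{Re}s_i>-1$, and smooth in $h$.

By $K_H$-equivariance, $Z^\alg(\mathsf w_0)$ can be computed at $x_\infty$. There $\zeta$ kills every wedge involving $\mathfrak t_H$, and is non-zero on $\bigwedge^b(\mathfrak p_H/\mathfrak t_H)$. So $\Th$ must be evaluated on $\bigwedge^k\mathfrak t_H$. By \eqref{eq:thom}, $Z^\alg(\mathsf w_0)$ is a non-zero multiple of $\prod_i\Gamma_\R(1+s_i)$.
\end{proof}

\subsection{Generic multiplicity one}
\begin{lemma}\label{l:orbits}
The group $H'(\C)$ has finitely many orbits on $\cF$. The stabiliser of a point outside the open orbit contains a cocharacter on which $(\det h_1,\det h_2)$ is non-trivial.
\end{lemma}
\begin{proof}
Consider equivalently the $H$-orbits of pairs consisting of a flag and a non-zero $v\in V$. The classification of $H$-orbits of flags \cite{MO} splits $\C^n$ into pieces, compatibly with the flag and with the two blocks. A piece is either a line in one block, entering the flag at a step $i$, or a plane $\langle a,a'\rangle$ with one vector in each block. In a plane, $a+a'$ enters at a step $i$ and the whole plane at a step $j>i$. Give the pieces the labels $[i,i]$ and $[i,j]$ respectively. If $v$ has zero component in some piece, scaling that piece gives the required cocharacter.

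Otherwise every piece meets $V$. Suppose that two labels satisfy $i'\le i$ and $j'\le j$. Then there is a map from the piece $[i,j]$ to the piece $[i',j']$ that respects the flag and the blocks and is non-zero on $V$. Adding a multiple of it to the identity removes a component of $v$, and we are in the previous case. If there is no such pair, the labels are nested and we are in the open orbit. Finiteness follows by scaling each component of $v$ to $0$ or $1$.
\end{proof}

\begin{lemma}\label{l:unique}
For $(s,t)$ outside a countable union of lines, the space of invariant functionals on $\mathscr W_{s,t}$ has dimension at most one.
\end{lemma}
\begin{proof}
For such $(s,t)$, the Mellin transform identifies the twisted coinvariants of $\cS_0$ under the scalars with a Harish-Chandra module induced from $H'\R_{>0}$. By Frobenius reciprocity, we must bound the $(\mathfrak h',K')$-coinvariants of $\pi_0\otimes\bchi''$. Here $K'=K_H\cap H'$, and $\bchi''$ differs from $\bchi_\infty$ by signs and an algebraic character.

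Let $\mathscr O$ be a non-open $H'(\C)$-orbit, with normal bundle $N_{\mathscr O}$. By Kashiwara's theorem, each local cohomology sheaf of $\delta_C$ along $\mathscr O$ has an exhaustive $\mathfrak h'$-stable filtration with graded pieces $\mathscr M\otimes\operatorname{Sym}^jN_{\mathscr O}\otimes\det N_{\mathscr O}$, where $\mathscr M$ is a $D$-module on $\mathscr O$. The bundle $\mathfrak s$ of isotropy Lie algebras acts trivially on $\mathscr M$. Let $z\in\mathfrak s$ come from the cocharacter of Lemma \ref{l:orbits}. We may assume that $d\bchi''(z)\notin\Z$. Then $z$ acts invertibly on the standard complex for the $\mathfrak s$-homology of a twisted graded piece. It acts by zero on the homology, which therefore vanishes.

By Hochschild--Serre, the twisted $\mathfrak h'$-homology of $R\Gamma_{\mathscr O}(\delta_C)$ vanishes. The open orbit $\cF'\cong H'(\C)$ is affine, and $\delta_C$ has no higher cohomology on $\cF$. So we may replace $\pi_0$ by $\Gamma(\cF',\delta_C)$.

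As $H'(\C)$ acts simply transitively on $\cF'$, the twisted $\mathfrak h'$-coinvariants of this module are the top twisted de Rham cohomology of $C\cap\cF'$. The reductive group $K'(\C)$ acts freely on $C\cap\cF'$. By \eqref{eq:CH}, the quotient is
\[
\Big\{v\in(\C^\times)^k:\sum v_i^2=1\Big\}\Big/T_H[2]=\Big\{y\in(\C^\times)^k:\sum y_i=1\Big\}.
\]
This is the complement of $k+1$ hyperplanes in general position in $\mathbb P^{k-1}$, and has Euler characteristic $\pm1$. Integration along the fibres identifies the $K'$-coinvariants with $H^{k-1}$ of a rank one local system on it. The exponent along $y_i=0$ is $\pm s_i/2$ modulo $\frac12\Z$. For generic exponents the cohomology lies in degree $k-1$ only \cite{Hat}, so it has dimension one.
\end{proof}

\subsection{Proof of Proposition \ref{p:arch}}
By Proposition \ref{p:fin} and \eqref{eq:tele}, some $Z_{\rm fin}(f)$ is holomorphic and non-zero at $(0,0)$. Take $f=f_\chi$ if the given $\chi$ is ramified, and $f=1_{\Z_p}$ if it is trivial. Dividing \eqref{eq:BF} by this function shows that $Z_\infty$ is a holomorphic family of continuous functionals near $(0,0)$.

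We claim that $Z_\infty(\,\cdot\,;0,0)\ne0$. By the theory of the Kirillov model \cite{Jac}, $W|_{\GL_{n-1}}$ can be any smooth Whittaker function with compact support modulo the unipotent group. Choose $W$ so that its integral against $\bchi_\infty$ over $(N\cap H)\backslash H'$, which is then entire, is non-zero at $(0,0)$. Let $\bar N_H\subset H$ be the unipotent group of the last row. By Dixmier--Malliavin, $W=\sum\pi(g_i)W_i$ with $g_i\in C_c^\infty(\bar N_H(\R))$. Put $\Phi_i(ze_n\bar u)=g(z)g_i(\bar u)$, for a bump function $g$ on $\R_{>0}$. Then $\sum Z_\infty(W_i,\Phi_i)$ is the above integral times a Mellin transform of $g$. This proves the claim.

By continuity, $Z_\infty(\mathsf w;0,0)\ne0$ for some $\mathsf w\in\pi_0\otimes\cS_0$. Lemma \ref{l:unique} gives
\[
Z_\infty(\mathsf w)Z^\alg(\mathsf w_0)=Z_\infty(\mathsf w_0)Z^\alg(\mathsf w)
\]
for generic $(s,t)$, hence near $(0,0)$. The left side is non-zero at $(0,0)$ by Lemma \ref{l:alg}.\qed

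\section{The automorphic exceptional zero formula}\label{s:B}

We now prove Theorem \ref{B}.

\subsection{The case $c=c_0$}
If $L(\pi\times\chi,c_0)=0$ for all even $\chi$, including $\chi=1$, then the zero measure has the required properties. So assume that this is not the case.

Let $\phi\in\mathsf F^b(\St)$ be the class of $\zeta$ and the new vector, scaled so as to be defined over $\overline\Q$. Let $f=f_\chi$, or let $\chi=1$ and $f=1_{\Z_p}$. By Proposition \ref{p:eis}, $\mu_\phi(f)$ is algebraic. We have $\tau(u)f=\chi_p(u)^{-1}f$ for $u\in\Z_p^\times$. Hence every fibre of $\nu$ contributes $\mu_\phi(f)$ to the integral of $\chi(\nu)\eta(\det h_2)\Xi([f]_K)$ over $X_{H,K}$.

This cup product is represented by the product of a cusp form and the form $E$ of Proposition \ref{p:eis}. As $\operatorname{vol}(K)\cdot[\Z_p^\times:\cU]$ is constant, $\mu_\phi(f)$ is a fixed non-zero multiple of \eqref{eq:BF} at $s=t=0$, with the vector $\mathsf w_0$ at infinity. Apply Propositions \ref{p:fin} and \ref{p:arch}, and use \eqref{eq:tele}. Let $\mu$ be the restriction of $\mu_\phi$ to $\Z_p^\times$, multiplied by the Dirac measure that cancels $\chi_p(u)$. This does not change the integral of $\log_p$, since the total mass is $0$. Put $\mathscr P=\mu_\phi(\Z_p)$. With Theorem \ref{t:abs} we obtain, for some $\Omega_\eta\in\C^\times$,
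\begin{equation}\label{eq:three}
\mu(\chi^{-1})=\mathsf a(\chi,0,0)\frac{\Lambda(\chi,c_0)}{\Omega_\eta},\qquad
\mathscr P=\mathsf a(1,0,0)\frac{E_p^{(c_0)}(c_0)L(\pi,c_0)}{\Omega_\eta},\qquad
\mu(\log_p)=\cL^\Aut_{\pi,m}\,\mathscr P .
\end{equation}

For even $n$, the factor \eqref{eq:smooth} is a non-zero constant. For odd $n$, repeat the construction with a second character $\eta'$ such that $\mathsf a_{\eta'}\ne\mathsf a_\eta$. The ratio $\Omega_{\eta'}/\Omega_\eta$ is algebraic, because some $L$-value is non-zero. The combination
\[
\mathsf a_\eta^{-1}(\mu,\mathscr P)-\mathsf a_{\eta'}^{-1}(\Omega_{\eta'}/\Omega_\eta)(\mu',\mathscr P')
\]
satisfies \eqref{eq:three} with $\mathsf a$ replaced by the non-zero constant $q^k(\mathsf a_{\eta'}^{-1}-\mathsf a_\eta^{-1})$. In both cases we absorb the constant, and a power of $p$, into the period. Since $\mu(\log_p)$ is the derivative of $\mu(\langle\cdot\rangle^s)$ at $0$, this proves the theorem for $c=c_0$.

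\subsection{The case $c=1$}
Here $n$ is odd. The functional equation gives, for even $\chi$,
\[
e_p^{(1)}(\chi,1+s)L^{(p)}(\pi\times\chi,1+s)=C(s)\,\chi(N_\pi)\,e_p^{(0)}(\chi^{-1},-s)L^{(p)}(\pi^\vee\times\chi^{-1},-s),
\]
where $C(s)$ is independent of $\chi$, and finite and non-zero at $0$. Push the measure $\mathscr L_p^{(0)}$ of $\pi^\vee$ forward by $x\mapsto x^{-1}$, and multiply it by the Dirac measure at $N_\pi^{-1}$. This gives \eqref{eq:interp} with $\Omega_{\pi,1}=C(0)\Omega_{\pi^\vee,0}$, and changes the sign of the derivative. Now take $\chi=1$, divide the functional equation by $1-p^s$ and let $s\to0$. We get $E_p^{(1)}(1)L(\pi,1)=-C(0)E_p^{(0)}(0)L(\pi^\vee,0)$. The two signs cancel, and $\cL^\Aut_{\pi^\vee,m}=\cL^\Aut_{\pi,m+1}$.\qed

\part{Siegel varieties and Fontaine--Mazur $\cL$-invariants}

From now on the hypotheses of Theorem \ref{A} are in force. They pass to $\pi^\vee$, and $\cL^\FM_{\pi^\vee,i}=\cL^\FM_{\pi,n-i}$. So it suffices to prove Theorem \ref{C} for $r=m$. Write $\cL=\cL^\FM_{\pi,m}$. Note that $\rho_\pi$ is absolutely irreducible, since it is semisimple and its restriction to $G_{\Q_p}$ is uniserial.

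\section{Boundary cohomology and degree shifting}\label{s:bdry}

\subsection{The group}
Let $n_0=1$ if $n=4$, and $n_0=0$ otherwise. Put $g=n+n_0$, $\wt G=\Sp_{2g}$ and $d=g(g+1)/2$. Note that $p>2g$. Let $Q=JU$ be the standard maximal parabolic with Levi subgroup $J=\GL_n\times\Sp_{2n_0}$, and let $\wt T=T\times T_0$ be the diagonal torus.

\begin{lemma}\label{l:y}
There is a parabolic $\wt P\subset\wt G$ with Levi subgroup $\wt M=M\times T_0$ such that $\wt P\cap J$ is standard, and the number $l$ of roots of $U$ lying in $\wt P$ satisfies
\[
b+n_0+l=d-1 .
\]
\end{lemma}
\begin{proof}
We define $\wt P$ by a cocharacter $y$. If $n=4$, take $y=(4,-1,-1,-2;3)$; then $l=9$ and $d=15$.

Otherwise choose a subset of $\{3,\dots,n\}$ with $n-m-1$ elements and sum $b+1$. For odd $n$ take $\{3\}\cup\{4,6,\dots,2m\}$. For even $n\ge6$, take $\{3,5,\dots,2m-1\}$ and increase its last two elements by $1$. In the list $1,1,3,4,\dots,n$, change the signs of the chosen entries, and let $y$ be the result in decreasing order. The two entries $1$ are in positions $m$ and $m+1$. An entry $-j$ makes exactly $j$ of the sums $y_i+y_{i'}$ with $i\le i'$ negative, namely those in which it has the largest absolute value. Hence $l=d-(b+1)$.
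\end{proof}

Let $\wt B\subset\wt P$ be the Borel subgroup for which $\alpha$ is positive, and so simple. Let $\varrho$ be its half-sum of positive roots. Let $\beta_+$ be the sum of the $l$ roots in the lemma; it is a character of $\wt M$.

\subsection{Running set-up}
Choose a large prime $\ell$ at which $\pi$ is unramified and $\bar\rho_\pi$ is decomposed generic. If $n_0=0$, let $\rho_0$ be the trivial character.

If $n_0=1$, let $\rho_0=\operatorname{Ad}^0V_pE$. Here $E/\Q$ is an elliptic curve without complex multiplication, with good ordinary reduction at $p$, and such that $\bar\rho_0$ is decomposed generic at $\ell$. The last condition excludes at most three values of $a_\ell(E)^2$ modulo $p$, so $E$ exists by the Chinese remainder theorem. Let $\theta_0$ be the unramified character of $T_0$ on the ordinary part of the cohomology attached to $E$.

Choose a continuous character $\kappa\colon\A^\times/\Q^\times\R_{>0}\to\cO^\times$, unramified at $\ell$, such that:
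\begin{itemize}
\item $\kappa_\infty=\operatorname{sgn}^{m+1}$, and $\kappa_p(u)=u^{w}$ near $1$ for some $w\in\Z_p\smallsetminus\Q$;
\item with $\rho'=\rho_\pi\otimes\kappa\omega^{-1-n_0}$, the reduction of $\wt\rho=\rho'\oplus\rho_0\oplus\rho'^\vee$ is decomposed generic at $\ell$.
\end{itemize}
The second condition excludes finitely many values of $\bar\kappa_\ell(\ell)$, and can be met by multiplying $\kappa$ by an even Dirichlet character.

Let $x$ be the spherical Hecke eigensystem of $\wt G$ defined by $\wt\rho$, and $\bar x$ its reduction. We use a small principal tame level prime to $\ell$. Define a character of $\wt M$ by
\[
\theta=(\kappa_p\circ\det\boxtimes\,\theta_0)\cdot\omega^{-\beta_+}.
\]
We have $\varrho=\varrho_J+\beta_+-\varrho_U$, where $\varrho_U=(\frac{n+1}2+n_0)\det$. So on the $i$-th coordinate of $T$,
\begin{equation}\label{eq:chars}
\theta\omega^\varrho=\kappa_p\,\omega^{-i-n_0},
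\end{equation}
which is the $i$-th diagonal character of $\rho'|_{G_{\Q_p}}$.

\begin{theorem}[{Yang--Zhu \cite[Thm.~1.5]{YZ}}]\label{t:YZ}
At every level $K_p$ and with coefficients in $\overline{\mathbb F}_p$, we have $H^i(X_{\wt G,K_p})_{\bar x}=0$ for $i<d$, and $H^i_c(X_{\wt G,K_p})_{\bar x}=0$ for $i>d$.
\end{theorem}

Indeed, $X_{\wt G,K_p}$ is a union of components of a Siegel variety, and $p$ exceeds the Coxeter number $2g$. Genericity at $\ell$ depends only on the image of the Satake parameter in $\mathrm{SO}_{2g+1}$, and holds by our choice of $\kappa$.

\subsection{The degree shifting argument}
For a representation $\sigma$ of $\wt M$ that is a successive extension of copies of $\one$ and $\St$, put
\[
\wt{\mathsf F}^i_?(\sigma)=\HH^i_?\big(\Ind_{\wt P^-}^{\wt G}(\sigma\otimes\theta)\big)_x,
\]
where $\wt P^-$ is opposite to $\wt P$. By Theorem \ref{t:YZ}, $\wt{\mathsf F}^i(\sigma)=0$ for $i<d$.

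\begin{proposition}\label{p:bdry}
The spherical Hecke algebra of $J$ acts on the complex computing $\wt{\mathsf F}^*_\partial(\sigma)$, functorially in $\sigma$. It has two eigensystems, which give a splitting $\wt{\mathsf F}^i_\partial=\mathsf F^i_+\oplus\mathsf F^i_-$.

Up to the twist by $\kappa$, the group $\mathsf F^i_+(\sigma)$ is a non-empty finite sum of copies of the part of $\HH^{i-l}\big(\Ind_{\wt P^-\cap J}^J(\sigma\otimes\theta_0)\big)$ belonging to $\pi$, to $\rho_0$ and to the sign $\operatorname{sgn}^{m+1}$. The group $\mathsf F_-$ has the same description in terms of $\pi^\vee$ and the $(n-m)$-th simple root, with another shift and twist.
\end{proposition}
\begin{proof}
The complex of a Borel--Serre stratum is a finite sum of parabolic inductions of the complexes of its Levi subgroup. The Hecke algebra acts through the Satake map; see \cite[\S5.4]{ACC} and \cite[\S9.3]{BGW}. By \cite{Sch}, eigensystems in the completed cohomology of general linear and symplectic groups carry Galois representations. An eigensystem for a stratum with Levi subgroup $\prod\GL_{n_i}\times\Sp_{2g'}$ thus has Galois representation $\bigoplus(\rho_i\oplus\rho_i^\vee)\oplus\rho''$, with $\dim\rho_i=n_i$.

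The three summands of $\wt\rho$ are irreducible, and only $\rho_0$ is self-dual. So only the stratum of $Q$ survives at $x$. On it $\rho_1$ is $\rho'$ or $\rho'^\vee$, and these are the two eigensystems.

By Frobenius reciprocity, we must compute the derived $U$-coinvariants of $\Ind_{\wt P^-}^{\wt G}(\sigma\otimes\theta)$ modulo $p^a$. Filter this representation by the $Q$-orbits on $\wt P^-\backslash\wt G$. For a unipotent subgroup $U'\subset U$, the derived coinvariants of $C_c^\infty(U'\backslash U,\cO/p^a)$ are free of rank one and lie in homological degree $\dim U/U'$. A torus acts on them by $\omega$ of its determinant on $\operatorname{Lie}U/\operatorname{Lie}U'$. This is the geometric lemma; compare \cite{Hey} and \cite[\S5.3]{ACC}.

The orbit of the identity therefore contributes $\Ind_{\wt P^-\cap J}^J(\sigma\otimes\theta\omega^{\beta_+})$ in degree $l$. Multiplication by $\kappa\circ\det$ removes the twist by $\kappa_p$. The stratum is formed with the full group $\mathrm O(n)$, so untwisting selects the sign $\kappa_\infty$. This is the description of $\mathsf F_+$.

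Next take the orbit of $-w_J$, where $w_J$ is the longest Weyl element of $J$. It exchanges the roots of $U$ inside and outside $\wt P$. Its contribution is the transport of the first by $-w_J$, twisted by the power $\omega^{2\varrho_U}$ of the determinant and placed in degree $\dim U-l$. This is the description of $\mathsf F_-$.

On the contribution of any orbit, small scalars in $\GL_n(\Z_p)$ act with generalised weights in $jw+\Z$, for an integer $j$ with $|j|\le n$. To see this, reduce to $\sigma=\one$ or $I(1)$; then $j$ is a sum of signs, one for each coordinate of $T$ that the Weyl element keeps in $\GL_n$. We have $j=n$ only for the first orbit, and $j=-n$ only for the second. Rational scalars act trivially on cohomology, so $\det\rho_1$ must have weight in $jw+\Z$. But $\det\rho'$ has weight in $nw+\Z$, and $w\notin\Q$. Hence the first orbit accounts for $\rho'$, the second for $\rho'^\vee$, and the others vanish at $x$.
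\end{proof}

\begin{corollary}\label{c:bdry}
\begin{enumerate}
\item $\wt{\mathsf F}^*_\partial(\mathcal E_{\ord})=0$.
\item $\mathsf F_+^i(\sigma)=0$ for $i<d-1$, and $\mathsf F^{d-1}_+(\one)=0$.
\item There is a Hecke eigenvector $\wt\phi\in\mathsf F_+^{d-1}(\St)$ such that $c_\lambda\wt\phi=0$ only if $\lambda$ is a multiple of $\log_p-\cL^\Aut_{\pi,m}\ord_p$.
\end{enumerate}
\end{corollary}
\begin{proof}
Use Lemmas \ref{l:class} and \ref{l:y}. If $n_0=1$, use also the K\"unneth formula, noting that the cohomology of $\SL_2$ belonging to $E$ begins in degree $1$.
\end{proof}

\section{Symplectic Hida families}\label{s:hida}

\subsection{Hida theory}
Let $R_0$ be the universal deformation ring over $L$ of the trivial character of $\wt M$. The corresponding ring for $\wt T$ is $R=R_0[\![X,Y]\!]$. Its universal character is that of $R_0$ times
\[
\exp\big((X\log_p+Y\ord_p)\circ\alpha\big).
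\]
For $R$-modules $\cA$ of finite length, the $p$-arithmetic cochain complex computing $\wt{\mathsf F}^*_?(I(\cA))$ is an exact contravariant functor of $\cA$. It thus has the form $\Hom_R(\cA,\cD_?)$, for a complex $\cD_?$ of injective torsion $R$-modules. We have a triangle $\cD_c\to\cD\to\cD_\partial$.

Let $C_?=\varinjlim_aC_{?,a}$, localised at $\bar x$, and let $\Ord$ denote derived ordinary parts. Define Pontryagin duals
\[
\cN^?_{B,i}=H^i(\Ord_{\wt B}C_?)^\vee,\qquad\cN^?_{P,i}=H^i(\SL_2(\Z_p),\Ord_{\wt P}C_?)^\vee .
\]
By Hida theory \cite{Hid}, \cite[\S5.2]{ACC}, these are the homology of perfect complexes over $\Lambda_B=\cO[\![\wt T(\Z_p)]\!]$ and $\Lambda_P=\cO[\![\wt M(\Z_p)/\SL_2(\Z_p)]\!]$. The specialisations at dominant algebraic weights compute ordinary cohomology at Iwahori and parahoric level. By Theorem \ref{t:YZ}, the minimal complexes lie in degrees $\le d$ for $?=c$, and in degrees $\ge d$ for $?=\varnothing$. In particular
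\begin{equation}\label{eq:tf}
\cN^c_{B,d}\text{ and }\cN^c_{P,d}\text{ are torsion-free.}
\end{equation}

On complexes with admissible cohomology, $\Ord$ computes the right adjoint of induction from the opposite parabolic \cite{HMS}. Hence $\wt{\mathsf F}^*_?(I(\cA))$ is dual to the $x$-part of the derived tensor product of $\cA\otimes\theta$ with the ordinary complex, over the completed group ring of $\wt T$. Passing to the limit over $\cA=R/\m_R^j$ gives:
\begin{itemize}
\item[(H1)] $H^i(\cD_?)$ is the Matlis dual of the completion of $\cN^?_{B,i}$ at $(x,\theta)$.
\end{itemize}
Let $x^+$ be the point given by $x$ and by the action of the Hecke algebra of $(\wt M,\SL_2(\Z_p))$ on $\theta$. The compact induction for $\GL_2$ is free over its spherical Hecke algebra. By \eqref{eq:sph}, $\wt{\mathsf F}^*_?(\mathcal E_{\ord})$ is therefore dual to the derived fibre of the $\wt P$-ordinary complex over that Hecke algebra, localised at $x$. Nakayama's lemma gives:
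\begin{itemize}
\item[(H2)] $\wt{\mathsf F}^*_?(\mathcal E_{\ord})=0$ if and only if all $\cN^?_{P,i}$ vanish at $x^+$.
\end{itemize}

On the local Hecke algebra containing $x^+$, the operator $T_p$ of the $\GL_2$-factor is a unit. The unit root of its Hecke polynomial then defines a character of $\wt T$. This character is trivial on $\alpha^\vee(\Z_p^\times)$ and specialises to $\theta$ at $x^+$. In the parabolic case we work only on this local factor. So in both cases, a point $z$ of the Hecke algebra has a unit-valued character $\theta_z$ of $\wt T$.

List the coordinate cocharacters of $\wt T$, their inverses and $0$, in decreasing order of pairing with $\varrho$. Composing $\theta_z\omega^\varrho$ with them gives characters $\psi_1,\dots,\psi_{2g+1}$ of $G_{\Q_p}$.

\subsection{Classical points}
Call $z$ \emph{good} if it comes from ordinary interior cohomology of an algebraic weight $\upsilon$ that is regular at every simple root of $\wt B$, except that $\langle\upsilon,\alpha^\vee\rangle=0$ in the parabolic case.

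\begin{lemma}\label{l:good}
At a good point $z$ there is a Galois representation of dimension $2g+1$ attached to the Hecke eigenvalues. Its restriction to $G_{\Q_p}$ is upper triangular with diagonal $\psi_1,\dots,\psi_{2g+1}$. In the parabolic case $\theta_z(\alpha^\vee(p))\ne1$.
\end{lemma}
\begin{proof}
The point comes from a discrete automorphic representation $\Pi$. Its component $\Pi_p$ is a constituent of the normalised principal series of the unramified character $\xi=\theta_z\upsilon^{-1}|\varrho|$. For each root $\beta$, the valuation of $\xi(\beta^\vee(p))$ is $-\langle\upsilon+\varrho,\beta^\vee\rangle$. So $\xi$ is regular.

By \cite{Rod}, the principal series is irreducible, except in the parabolic case when $\theta_z(\alpha^\vee(p))=1$. It then has two constituents, induced from a character and from a Steinberg representation of $\wt M$. Only the first has an ordinary vector fixed by $\SL_2(\Z_p)$. Thus $\Pi_p$ is unramified in all cases.

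By \cite{Art} and \cite[Thm.~2.1.1]{BLGGT}, $\Pi$ has a Galois representation that is crystalline at $p$, with Hodge--Tate weights given by $\upsilon+\varrho$ and Frobenius eigenvalues given by $\xi$. The Newton and Hodge polygons agree, and weak admissibility gives the flag.

A non-trivial Arthur $\SL_2$ would produce two Frobenius eigenvalues at $\ell$ with ratio $\ell$, which $\bar x$ forbids. So $\Pi$ transfers to an isobaric sum of unitary cuspidal representations. By the Jacquet--Shalika bound, no two of its Satake parameters at $p$ have ratio $p$. This excludes $\theta_z(\alpha^\vee(p))=1$ in the parabolic case.
\end{proof}

\subsection{The Benois--Colmez--Greenberg--Stevens formula}
\begin{proposition}\label{p:gal}
Let $\T$ be a reduced quotient of one of these Hecke algebras in which good points are Zariski dense. Suppose that it contains the point $(x,\theta)$, respectively $x^+$. Let $(\widehat\T,\m)$ be the completed local ring there, viewed as an $R$-algebra. Then
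\[
Y+\cL X\in\m X\quad\text{in }\widehat\T .
\]
\end{proposition}
\begin{proof}
By Lemma \ref{l:good} and density, there is a continuous pseudocharacter $\mathsf t\colon G_\Q\to\T$ whose restriction to $G_{\Q_p}$ is $\sum\psi_i$. Let $\mathscr E=\widehat\T[G_\Q]/\ker\mathsf t$, a Cayley--Hamilton algebra, and let $\mathscr E_p$ be the image of $\widehat\T[G_{\Q_p}]$. The $\psi_i$ are distinct modulo $\m$, by \eqref{eq:chars} and $w\notin\Q$. They therefore factor through $\mathscr E_p$. By density again,
\begin{equation}\label{eq:ordid}
\big(y_1-\psi_1(y_1)\big)\cdots\big(y_{2g+1}-\psi_{2g+1}(y_{2g+1})\big)=0\qquad\text{for all }y_i\in\mathscr E_p.
\end{equation}
So $(\psi_i)\colon\mathscr E_p\to\widehat\T^{2g+1}$ is surjective with nilpotent kernel. Lift the standard idempotents to orthogonal idempotents $\mathsf e_i\in\mathscr E_p$. They have trace $1$, so $\mathsf e_i\mathscr E\mathsf e_i=\widehat\T\mathsf e_i$ \cite[\S1.2]{BC}. For $j>i$ and $y\in\mathscr E_p$, take in \eqref{eq:ordid} the elements $\mathsf e_j$ before position $i$, then $\mathsf e_jy\mathsf e_i$, then $\mathsf e_i$ afterwards. This shows that $\mathsf e_j\mathscr E_p\mathsf e_i=0$.

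As $\alpha$ is simple, the coordinates $m$ and $m+1$ of $T$ occupy adjacent positions $i$ and $i+1$ in our list. By \eqref{eq:chars}, the surjection $\rho'\colon\mathscr E\to M_n(L)$ sends $\mathsf e_i$ and $\mathsf e_{i+1}$ to idempotents of rank one. Hence some product of elements of $\mathsf e_i\mathscr E\mathsf e_{i+1}$ and $\mathsf e_{i+1}\mathscr E\mathsf e_i$ is a unit in $\widehat\T\mathsf e_i$. It follows that $\mathsf e_i\mathscr E\mathsf e_{i+1}$ is free of rank one.

Compressing $\mathscr E_p$ by $\mathsf e_i+\mathsf e_{i+1}$ thus gives a continuous extension of $\psi_{i+1}$ by $\psi_i$ over $\widehat\T$. Its reduction is the class $*_m$, and
\[
\psi_i/\psi_{i+1}=\omega\cdot\exp\big(2(X\log_p+Y\ord_p)\big).
\]
Put $\mathfrak a=(X,Y)\widehat\T$. Modulo $\mathfrak a$ the extension is a cocycle with values in $\widehat\T/\mathfrak a\,(1)$. Lift it $L$-linearly to $\widehat\T/\m\mathfrak a\,(1)$ and subtract it from the original cocycle. The coboundary of the difference shows that the cup product $\langle X\log_p+Y\ord_p,*_m\rangle$ vanishes in $\mathfrak a/\m\mathfrak a$.

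Since $*_m$ is non-crystalline, $\langle\ord_p,*_m\rangle\ne0$, and so $Y+\cL X\in\m\mathfrak a$. Nakayama's lemma now gives $\mathfrak a=X\widehat\T$.
\end{proof}

\begin{corollary}\label{c:div}
The module $H^d(\cD_c)$ is $X$-divisible. If $v\in H^d(\cD_c)$ and $Xv$ is killed by the maximal ideal of the Hecke algebra at $(x,\theta)$, then $(Y+\cL X)v=0$.
\end{corollary}
\begin{proof}
The element $X$ is a coordinate on weight space, so divisibility follows from \eqref{eq:tf} and (H1).

We claim that the modules $\cN^\partial_{B,i}$ are $\Lambda_B$-torsion at $(x,\theta)$. By Proposition \ref{p:bdry}, it suffices to show that no Hida family for $\GL_n$ through $\pi$ or $\pi^\vee$ dominates weight space. The boundary cohomology of $\GL_n$ vanishes at these points. Such a family would therefore give interior cohomology in a Zariski dense set of algebraic weights. But interior cohomology requires an essentially self-dual weight \cite[II.6.12]{BW}, and for $n\ge3$ these are not dense.

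Let $\cN_!$ be the image of $\cN_{B,d}$ in $\cN^c_{B,d}$, and let $\T$ be its Hecke algebra. By the claim and \eqref{eq:tf}, $\T$ agrees at $(x,\theta)$ with the Hecke algebra of $\cN^c_{B,d}$. At regular algebraic weights outside a proper closed subset, the fibre of $\cN_!$ is dual to ordinary interior cohomology. This is semisimple, since the ordinary part of each $\Pi_p$ is at most a line. As $\cN_!$ is torsion-free, $\T$ is reduced and good points are dense. Now apply Proposition \ref{p:gal}.
\end{proof}

\subsection{Ihara's lemma at $p$}
\begin{proposition}\label{p:ihara}
We have $\wt{\mathsf F}^d(\one)=0$.
\end{proposition}
\begin{proof}
Since $\wt{\mathsf F}^{d-1}(\St)=0$, it is enough to show that $\wt{\mathsf F}^*(\mathcal E_{\ord})=0$. Suppose not. By Corollary \ref{c:bdry}(1) and (H2), the modules $\cN_{P,i}$ and $\cN^c_{P,i}$ agree at $x^+$ and are not all zero there. They are thus concentrated in degree $d$, and torsion-free by \eqref{eq:tf}.

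Let the domain $\T$ define a component of their support through $x^+$. It dominates a component of $\operatorname{Spec}\Lambda_P$, and the boundary vanishes near $x^+$. So good points are dense in it. We have $X=0$ in $\widehat\T$, and Proposition \ref{p:gal} gives $Y=0$. Thus $\theta_z(\alpha^\vee(p))=1$ at every point $z$ of $\T$. This contradicts Lemma \ref{l:good}.
\end{proof}

\section{Equality of $\cL$-invariants}\label{s:C}

We now prove Theorem \ref{C}. Put $\lambda=\log_p-\cL\ord_p$. By Corollary \ref{c:bdry}(3), we must show that $c_\lambda\wt\phi=0$.

Let $R_1=R/(X^2,Y+\cL X)$, and view $R_0$ as $R/(X,Y)$. The sequence $0\to R_0\xrightarrow{X}R_1\to R_0\to0$ gives connecting maps
\[
\mathsf d\colon\Ext^i_R(R_0,-)\to\Ext_R^{i+1}(R_0,-).
\]
For $\sigma=\one$ or $I(1)$, put $\widehat{\mathsf F}^i_?(\sigma)=\varinjlim_j\wt{\mathsf F}^i_?(\sigma\otimes R_0/\m_{R_0}^j)$. Then $\widehat{\mathsf F}^i_?(I(1))=\Ext^i_R(R_0,\cD_?)$. Restriction to constant functions gives
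\[
\res\colon\Ext^i_R(R_0,\cD_?)\to\widehat{\mathsf F}^i_?(\one).
\]
Let $\phi_0\in\Ext^{d-1}_R(R_0,\cD_\partial)$ be the image of $\wt\phi$. The character of $\wt T$ over $R_1$ is that over $R_0$ times $1+X\lambda\circ\alpha$. By the construction of $\mathcal E_\lambda$, the class $\res(\mathsf d\phi_0)$ is therefore the image of $c_\lambda\wt\phi$. The map $\mathsf F^d_+(\one)\to\widehat{\mathsf F}_+^d(\one)$ is injective, because $\mathsf F_+^{d-1}(\one)=0$. So it suffices to show that $\res(\mathsf d\phi_0)=0$.

Let $\delta\colon\cD_\partial\to\cD_c[1]$ be the boundary map, and put $D=H^d(\cD_c)$. This is the top cohomology of $\cD_c$. The class $\delta\phi_0$ thus has an image $v_0\in\Hom_R(R_0,D)\subset D$. As it comes from the eigenvector $\wt\phi$, this image is killed by the maximal ideal of the Hecke algebra.

By Corollary \ref{c:div}, we can write $v_0=Xv$, and then $X^2v=(Y+\cL X)v=0$. So $v_0$ extends to a map $R_1\to D$. In other words $\mathsf dv_0=0$ in $\Ext^1_R(R_0,D)$. It follows that $\delta\mathsf d\phi_0$ comes from $\Ext^{d+1}_R(R_0,\tau_{\le d-1}\cD_c)$.

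The complex $\cD$ has no cohomology below degree $d$. Hence $\delta$ identifies $(\tau_{\le d-2}\cD_\partial)[-1]$ with $\tau_{\le d-1}\cD_c$. By exactness we may therefore write
\[
\mathsf d\phi_0=\phi_1+\phi_2,
\]
where $\phi_1$ comes from $\Ext^d_R(R_0,\cD)$ and $\phi_2$ comes from $\Ext^d_R(R_0,\tau_{\le d-2}\cD_\partial)$.

By Proposition \ref{p:ihara} and d\'evissage, $\widehat{\mathsf F}^d(\one)=0$, so $\res(\phi_1)=0$. By Corollary \ref{c:bdry}(2), the cohomology of $\tau_{\le d-2}\cD_\partial$ belongs entirely to the eigensystem of $\pi^\vee$. So $\res(\phi_2)$ lies in $\widehat{\mathsf F}^d_-(\one)$. But $\res(\mathsf d\phi_0)$ lies in $\widehat{\mathsf F}^d_+(\one)$, and hence it vanishes.

This proves Theorem \ref{C}. Together with Theorem \ref{B}, it proves Theorem \ref{A}.\qed

\end{document}
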